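\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\algrenewcommand\algorithmicrequire{\textbf{Input:}}
\algrenewcommand\algorithmicensure{\textbf{Output:}}
\newcommand{\cl}{\mathsf{cl}}
\newcommand{\load}{\mathsf{load}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\Grow}{\mathsf{Grow}}
\newcommand{\Attempt}{\mathsf{Attempt}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\tO}{\widetilde{O}}

\title{Finding Non-trivial Minimizers of Submodular Functions\\ with a Nearly Optimal Number of Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

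\begin{document}
\maketitle

\begin{abstract}
We give a randomized polynomial time algorithm that minimizes an {\em arbitrary} submodular function over the non-empty proper subsets of an $n$-element set with $n^2\log^{O(1)}(nM)$ value queries, when the values are integers of magnitude at most $M$. Such a bound was known for symmetric functions, while the standard bound for general functions is $O(n^3\log n)$. Graur, Pollner, Ramaswamy and Weinberg proved a quadratic lower bound, so for polynomially bounded functions the query complexity of this problem is $\widetilde{\Theta}(n^2)$.
\end{abstract}

\section{Introduction}

How many evaluations does it take to minimize a submodular function? The setting is as follows. There is a known ground set $V$ of size $n$ and an unknown function $f$ satisfying
\begin{equation}\label{eq:sub}
f(A)+f(B)\ \ge\ f(A\cup B)+f(A\cap B)
\end{equation}
for all $A,B\subseteq V$. A query is a set $S$, and the answer is $f(S)$. In submodular function minimization (SFM) we want a set of least value. In {\em non-trivial} SFM the sets $\emptyset$ and $V$ are not allowed. The second version is the one that captures connectivity. For the cut function of a graph, digraph or hypergraph, the two trivial sets have value zero, and a non-trivial minimizer is a global minimum cut.

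Most of what is known about non-trivial SFM assumes {\em symmetry}, that is, $f(S)=f(V\setminus S)$. For symmetric functions, Queyranne~\cite{Que98} gives an $O(n^3)$-query algorithm, and Chekuri and Quanrud~\cite{CQ21} give a randomized one with $\tO(n^2)$ queries. The search for a matching lower bound motivated much of the work on cut queries. Here Liao and Chakrabarty~\cite{LC24} showed that connectivity of weighted undirected graphs is not a hard case, as $O(n)$ queries suffice in expectation.

In this paper we consider non-trivial SFM with no symmetry assumption. The standard algorithm fixes one element and tries each other element on the opposite side of it. This takes $2(n-1)$ calls to SFM, and so $O(n^3\log n)$ queries~\cite{Jiang22,EN26}. Graur, Pollner, Ramaswamy and Weinberg~\cite{GPRW20} proved a lower bound of $\binom n2$ queries, which leaves a gap of a factor of $n$. Our main result closes this gap up to polylogarithmic factors.

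\begin{theorem}\label{thm:main}
There is a randomized polynomial time algorithm which, given $M$ and value query access to a submodular function $f:2^V\to\{-M,\dots,M\}$, makes $n^2\log^{O(1)}(nM)$ queries and, with probability at least $1-1/n$, returns a minimizer of $f$ over the sets $\emptyset\neq S\subsetneq V$.

The same holds if $f$ is only {\em crossing} submodular, that is, if \eqref{eq:sub} is only required when $A\cap B\ne\emptyset$ and $A\cup B\neq V$.
\end{theorem}

To compare Theorem~\ref{thm:main} with the lower bound, we need the latter for bounded-error algorithms and for small values. We claim no novelty for this version, but include its short proof.

\begin{theorem}[cf.\ \cite{GPRW20}]\label{thm:lower}
Any algorithm that finds a non-trivial minimizer of every submodular $f:2^V\to\{0,\dots,2n\}$ with probability at least $2/3$ makes $\Omega(n^2)$ queries.
\end{theorem}

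\paragraph{Perspective.}
Together the two theorems determine the randomized query complexity of non-trivial SFM, up to polylogarithmic factors, whenever $2n\le M\le 2^{\mathrm{polylog}\,n}$. No such tight bound has been published for ordinary SFM or for symmetric SFM. Theorem~\ref{thm:main} also shows that the $\tO(n^2)$ bound of~\cite{CQ21} does not need symmetry, although its proof relies on it. Our algorithm is Monte Carlo and only weakly polynomial, and we have not tried to make the power of the logarithm small. We do not settle whether {\em symmetric} functions need more than linearly many queries.

\subsection{Technical Contribution}\label{sec:tech}

It suffices to minimize $f$ over the non-empty sets. Let $S^*$ be a minimizer, and suppose $|S^*|\approx k$. Then a random set of $\tO(n/k)$ {\em sources} contains an element of $S^*$. One SFM call per source is too expensive when $k$ is small, so the sources have to share their work.

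For symmetric functions this is done with isolating cuts~\cite{LP20,CQ21,MN21}, which give the sources {\em disjoint} regions to search in. Without symmetry there are no such regions. The best set containing a typical source may be all of $V$, even though $S^*$ is small.

\paragraph{\em Charging for elements.}
To keep sets small we charge a price $p$ for each element, and minimize $f(Y)+p|Y|$ over the supersets $Y$ of a given set $A$. Call the solution the {\em closure} of $A$. Closures are monotone in $A$. So we can compute the closure of many sources together, split the sources in two, and continue inside that closure. Prices and this kind of divide and conquer appear in the $(1+\varepsilon)$-approximation algorithms of Mosenzon~\cite{Mos25} and Quanrud~\cite{Qua25} for directed minimum cut.

For an exact answer we need $p<1/k$. The difficulty is that at such a low price the closure of even two sources may be huge, and then the divide and conquer saves nothing. We measure this by a {\em mass} $\mu(A)$, which bounds the size of the closure of $A$. What we need is a hierarchy of the sources whose $d$th level has $\tO(2^d)$ groups, each of mass $\tO(n/2^d)$. Such a hierarchy is trivial to find at a high price. Halving the price can double every mass, so the hierarchy has to be rebuilt after each halving.

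\paragraph{\em Our algorithm in a nutshell.}
We rebuild it bottom-up, in the style of Bor\r{u}vka's algorithm. Every group tries to absorb the elements that add little to its mass. There are two outcomes.
\begin{itemize}
\item The group absorbs little. We show that if it met $S^*$, then it now contains {\em all} of $S^*$. We set this small set aside for a recursive call and drop the group's sources.
\item The group absorbs a lot. Only a few such groups can be pairwise disjoint, so we can pair most of them with a group that they intersect. Mass is subadditive on intersecting sets, so these pairs form the next level of the new hierarchy.
\end{itemize}
Thus the sources which cannot be grouped at the lower price are ones that we can solve exactly by recursion. The absorption tests pair every group with elements from all of $V$. We run them together by a two-dimensional divide and conquer along the {\em previous} hierarchy. At depth $j$ it has $\tO(4^j)$ SFM instances of size $\tO(n/2^j)$, which is where the bound $\tO(n^2)$ comes from.

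\subsection{Related Works}

For ordinary SFM, Lee, Sidford and Wong~\cite{LSW15} obtain $O(n^2\log(nM))$ queries. Jiang~\cite{Jiang22} obtains $O(n^2\log n)$ queries in exponential time, and Ene and Nguyen~\cite{EN26} obtain the same bound in strongly polynomial time. Deterministic algorithms need $\Omega(n\log n)$ queries~\cite{CGJS22}. Graur, Jiang and Sidford~\cite{GJS23} minimize with $\tO(n\cdot\mathrm{poly}(k))$ queries when there is a minimizer of size at most $k$. Using their algorithm for each source when $k$ is small would give $n^{3-c}$ queries for some $c>0$. Reaching $n^2$ in that way would need a linear dependence on $k$.

For explicitly given digraphs, Hao and Orlin~\cite{HO94} find a global minimum cut in the time of one push-relabel computation, and Cen et al.~\cite{CLNPQS21} do so with $\tO(\sqrt n)$ maximum flows. These algorithms work with the edges of the graph, which have no counterpart under a value oracle. For undirected graphs in the cut query model, see~\cite{RSW18,AEGLMN22,LC24}. For hypergraphs see~\cite{CL26}, and for a recent account of symmetric SFM see~\cite{FW26}.

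\section{Preliminaries and Subroutines}\label{sec:prelim}

A function is {\em intersecting submodular} if \eqref{eq:sub} holds whenever $A\cap B\neq\emptyset$. The {\em non-empty problem} is to minimize such a function over the non-empty sets.

\begin{proposition}\label{prop:root}
Non-trivial minimization of a crossing submodular function reduces to two instances of the non-empty problem on $n-1$ elements.
\end{proposition}
\begin{proof}
Fix $\rho\in V$. The functions $S\mapsto f(S)$ and $S\mapsto f(V\setminus S)$ are intersecting submodular on $V\setminus\{\rho\}$. Every non-trivial set is a non-empty subset of $V\setminus\{\rho\}$ or the complement of one.
\end{proof}

We use the following result as a black box. It is our only external ingredient.

\begin{lemma}[\cite{EN26}, deterministic version]\label{lem:sfm}
A minimizer of a real-valued submodular function on $u\ge2$ elements can be found deterministically with $O(u^2\log u)$ value queries and polynomially many arithmetic operations.
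\end{lemma}

From now on $f$ is intersecting submodular on $V$, with $|V|=n$ and values in $\{-M,\dots,M\}$. Let $\lambda$ be its minimum over the non-empty sets, and fix a non-empty $S^*$ with $f(S^*)=\lambda$.

\begin{definition}[Mass]
For a price $p>0$ and non-empty sets $Y,A\subseteq V$, let
\[
F_p(Y)=\frac{f(Y)-\lambda}{p}+|Y|,\qquad \mu_p(A)=\min_{Y\supseteq A}F_p(Y).
\]
We call $\mu_p(A)$ the {\em mass} of $A$, and write $\mu_p(X\mid A)=\mu_p(A\cup X)-\mu_p(A)$.
\end{definition}

We omit $p$ when it is clear. The algorithm does not know $\lambda$, and masses appear only in the analysis.

\begin{lemma}\label{lem:mass}
Let $A,B$ be non-empty.
\begin{enumerate}
\item[(a)] $\mu$ is monotone, $|A|\le\mu(A)$, and $\mu_p(A)\le2\mu_{2p}(A)$.
\item[(b)] If $A\cap B\ne\emptyset$, then $\mu(A\cup B)+\mu(A\cap B)\le\mu(A)+\mu(B)$. Consequently $\mu(A\cup B)\le\mu(A)+\mu(B)$ for such sets, and $\mu(X\mid A)$ is subadditive in $X$ and non-increasing in $A$.
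\item[(c)] If $s\in S^*$, then $\mu(\{s\})\le|S^*|$. If $A\cap S^*\neq\emptyset$, then $\mu(S^*\mid A)\le|S^*\setminus A|$.
\end{enumerate}
\end{lemma}

Part (c) is the only place where we use that $S^*$ is a global minimizer. Next we define closures, allowing a reward of $w$ for each element of a set $R$ that is picked up.

\begin{definition}[Closure]
For a non-empty $A$, a set $R$ and an integer $w\geq0$, let $\cl_w(A,R)$ be the unique inclusion-minimal minimizer of $F_p(Y)-w|Y\cap R|$ over the sets $Y\supseteq A$.
\end{definition}

\begin{lemma}\label{lem:closure}
Let $C=\cl_w(A,R)$ and $I=C\cap R$.
\begin{enumerate}
\item[(a)] If $A\subseteq A'$ and $R\subseteq R'$, then $C\subseteq\cl_w(A',R')$.
\item[(b)] $|C|\le\mu(A)+w|R|$ and $\mu(I\mid A)\le w|I|$.
\item[(c)] If $v\in R$ and $\mu(\{v\}\mid A)<w$, then $v\in I$.
\item[(d)] If $p=M/2^i$ and we are given a set $D\supseteq C$, then $C$ can be computed with $O(|D|^2\log(2|D|))$ queries.
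\end{enumerate}
\end{lemma}

Part (a) is an instance of Topkis's monotonicity theorem~\cite{Top78}. Finally, we need a standard type of sampling bound.

\begin{lemma}\label{lem:sample}
Let $A\neq\emptyset$ and $E\subseteq V$, and let $R$ be a uniformly random subset of $V$ of size $r\ge1$. Then
\[
\Ex\Big[\sum_{v\in E}\mu\big(\{v\}\mid A\cup(E\cap R)\big)\Big]\ \le\ \frac nr\,\mu(E\mid A).
\]
\end{lemma}

Lemmas~\ref{lem:mass}, \ref{lem:closure} and~\ref{lem:sample} are proved in Appendix~\ref{app}.

\section{Randomized $\tO(n^2)$-Query Algorithm}\label{sec:alg}

Section~\ref{sec:idea} describes how groups grow and how their tests are run together. Section~\ref{sec:full} uses this to rebuild the hierarchy, and proves Theorem~\ref{thm:main}.

\paragraph{Parameters.}
The algorithm recurses on subsets of the ground set. Let $n_0\geq 2$ be the size of the ground set in Theorem~\ref{thm:main}, and let $n\le n_0$ be the size of the current ground set $V$. Assume $M\ge1$, and put
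\[
L=\lceil\log_2(n_0M)\rceil+10,\qquad W=36L^3n,\qquad \Lambda=5LW,\qquad d_0=\lceil17+11\log_2L\rceil .
\]
We try every power of two $k<2n$, of which there are at most $L$. We call $k$ {\em correct} if $k/2<|S^*|\le k$. Given $k$, let $h$ be the integer with
\begin{equation}\label{eq:h}
4Ln/k\ \le\ 2^h\ <\ 8Ln/k .
\end{equation}
Then $h+1\le2L$. The case $h\le d_0$ will be handled directly, so assume $h>d_0$ for now.

\begin{definition}[Hierarchy]
A {\em hierarchy} on a set $Z\subseteq V$ of sources is a sequence $\cQ=(\cQ_{d_0},\dots,\cQ_h)$ of partitions of $Z$ such that each refines the previous one, $\cQ_h$ consists of singletons, and $|\cQ_j|\le2L\cdot2^j$ for all $j$. It is {\em $p$-light} if $\mu_p(Q)\le\Lambda/2^j$ for all $j$ and all $Q\in\cQ_j$.
\end{definition}

\subsection{The Main Idea: Growing all groups at once}\label{sec:idea}

Fix a price $p=M/2^i$, a hierarchy $\cQ$ on $Z$, and a depth $d$ with $d_0<d\le h$. Given a set $R$, list it in a fixed order and halve it as evenly as possible, $j$ times over. This gives $2^j$ {\em batches of depth $j$}, each of size at most $\lceil|R|/2^j\rceil$. Some may be empty.

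We first show how to compute the closures of many sets against all batches.

\begin{lemma}\label{lem:batch}
Let $B_1,\dots,B_N$ be sets that each meet $Z$, where $N\le2L\cdot2^d$. Let $R$ and $w$ be such that $w|R'|\le W/2^j$ for every batch $R'$ of every depth $j\le d$. There is a deterministic procedure which makes $n^2L^{O(1)}$ queries, and either aborts or returns $\cl_w(B_a,R')$ for all $a\le N$ and all batches $R'$ of depth $d$. It does not abort if $\cQ$ is $2p$-light and $\mu_p(B_a)\le2\Lambda/2^d$ for all $a$.
\end{lemma}

\begin{proof}
Choose a representative in $B_a\cap Z$ for each $a$. The partitions $\cQ_j$ are nested. So we can order the sets $B_a$ in such a way that, for every $j$, those with representatives in the same part of $\cQ_j$ are consecutive.

For $d_0\le j\le d$, cut this list wherever the part of $\cQ_j$ changes, and also at every position divisible by $2^{d-j}$. Call the pieces {\em blocks of depth $j$}, and identify a block with the union of its sets. There are at most $2L\cdot 2^j+2L\cdot2^j=4L\cdot2^j$ blocks of depth $j$. Each block of depth $j>d_0$ is contained in a block of depth $j-1$, its parent. The same is true of batches. The blocks of depth $d$ are the individual sets $B_a$.

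For $j=d_0,\dots,d$, compute $\cl_w(B,R')$ for every block $B$ and batch $R'$ of depth $j$, using Lemma~\ref{lem:closure}(d). For $j=d_0$ take $D=V$. For $j>d_0$ take $D$ to be the closure computed for the parents of $B$ and $R'$, which is valid by Lemma~\ref{lem:closure}(a). Abort if a closure of depth $j$ has more than $5\Lambda/2^j$ elements.

There are at most $4L\cdot4^j$ closures of depth $j$. Those of depth $d_0$ cost $O(L\cdot4^{d_0}\cdot n^2L)$ queries in total. Those of a depth $j>d_0$ cost
\[
O\big(L\cdot4^j\cdot(10\Lambda/2^j)^2\cdot L\big)=O(L^2\Lambda^2).
\]
Since $4^{d_0}=L^{O(1)}$, $\Lambda=180L^4n$ and $d\le 2L$, the total is $n^2L^{O(1)}$.

Now assume the two conditions at the end of the statement. A block $B$ of depth $j$ consists of at most $2^{d-j}$ sets $B_a$, all of which meet one part $Q\in\cQ_j$. We add them to $Q$ one at a time. Lemma~\ref{lem:mass}(a),(b) gives
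\[
\mu_p(B)\ \le\ \mu_p(Q)+2^{d-j}\cdot\frac{2\Lambda}{2^d}\ \le\ 2\mu_{2p}(Q)+\frac{2\Lambda}{2^j}\ \le\ \frac{4\Lambda}{2^j}.
\]
By Lemma~\ref{lem:closure}(b), every closure of depth $j$ has at most $(4\Lambda+W)/2^j\le5\Lambda/2^j$ elements. So there is no abort.
\end{proof}

The growth procedure is Algorithm~\ref{alg:grow}. It first offers large rewards on a few random elements, and then smaller rewards on more and more elements. Each group keeps what its closures pick up, until it has collected a total reward of $W/2^d$.

\begin{algorithm}[ht]
\caption{$\Grow(d,\cP)$}\label{alg:grow}
\begin{algorithmic}[1]
\Require A family $\cP$ of at most $2L\cdot2^d$ non-empty subsets of $Z$, called {\em groups}.
\Ensure A set $G^+\supseteq G$ for every group $G$.
\State $G^+\gets G$ and $\load(G)\gets0$ for every $G\in\cP$.
\For{$3L$ {\em passes}}
  \For{$m=k,k/2,\dots,1$} \Comment{one {\em round}}
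    \State $w\gets4Lm$. Let $R$ be a uniformly random subset of $V$ of size $\lceil n/m\rceil$.
    \State Use Lemma~\ref{lem:batch} to compute $I(G,R')=R'\cap\cl_w(G^+,R')$ for all $G\in\cP$ and all batches $R'$ of depth $d$. \label{line:batch}
    \For{each $G\in\cP$ and each batch $R'$ of depth $d$}
      \If{$\load(G)<W/2^d$} \label{line:test}
        \State $G^+\gets G^+\cup I(G,R')$ and $\load(G)\gets\load(G)+w\,|I(G,R')|$.
      \EndIf
    \EndFor
  \EndFor
\EndFor
\State Call $G$ {\em full} if $\load(G)\ge W/2^d$.
\end{algorithmic}
\end{algorithm}

There are at most $3L^2$ rounds. In each round $w|R|\le4L(n+m)\le12Ln$. By \eqref{eq:h}, a batch $R'$ of depth $j\le h$ satisfies
\begin{equation}\label{eq:batchmass}
w|R'|\ \le\ \frac{w|R|}{2^j}+4Lk\ \le\ \frac{12Ln+32L^2n}{2^j}\ \le\ \frac W{2^j}.
\end{equation}
So Lemma~\ref{lem:batch} applies in Line~\ref{line:batch}, and $\Grow$ makes $n^2L^{O(1)}$ queries. If that procedure aborts, so does $\Grow$.

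The next lemma says that growth adds little mass, and that most full groups intersect others.

\begin{lemma}\label{lem:full}
\begin{enumerate}
\item[(a)] At all times, $\mu(G^+)\le\mu(G)+2W/2^d$ for every group $G$.
\item[(b)] Any family of full groups whose sets $G^+$ are pairwise disjoint has at most $2^d$ members.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $B$ be the set $G^+$ at the start of a round. Lemma~\ref{lem:closure}(b) gives $\mu(I(G,R')\mid B)\le w|I(G,R')|$ for each batch $R'$. Since $\mu(\,\cdot\mid B)$ is subadditive, the mass of $G^+$ rises during the round by at most the rise in $\load(G)$. The load is only increased when it is below $W/2^d$, and by \eqref{eq:batchmass} each increase is at most $W/2^d$.

(b) Give each element $v$ a weight equal to the sum of $w$ over the rounds in which $v\in R$. The total weight of $V$ is at most $3L^2\cdot12Ln=W$. The batches of a round are disjoint, so $\load(G)$ is at most the weight of $G^+$. Thus for a full group, $G^+$ has weight at least $W/2^d$.
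\end{proof}

We now show that a group which meets $S^*$ and does not become full contains $S^*$ at the end.

\begin{lemma}\label{lem:cover}
Suppose $|S^*|\le k$, and let $G$ be a group that meets $S^*$. The probability that $\Grow$ ends without aborting, with $G$ not full and $S^*\not\subseteq G^+$, is at most $4^{-L}$.
\end{lemma}

\begin{proof}
Consider the process for $G$ alone, in which closures are always computed and the test in Line~\ref{line:test} is omitted. It agrees with the real process whenever there is no abort and $G$ ends up not full. So it suffices to show that this process ends with $S^*\subseteq G^+$ with probability at least $1-4^{-L}$.

Fix a pass, and condition on everything before it. Let $G_m$ be the set $G^+$ just before the round with parameter $m$, and let $X=S^*\setminus G_k$. By Lemma~\ref{lem:mass}(b),(c), for every $m$,
\begin{equation}\label{eq:X}
\mu(X\mid G_m)\ \le\ \mu(X\mid G_k)\ \le\ |X|\ \le\ k .
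\end{equation}
Define $E_k=X$ and, for $m\ge2$,
\[
E_{m/2}=\big\{v\in E_m:\ \mu(\{v\}\mid G_{m/2})<4L\cdot m/2\big\}.
\]
Every $v\in E_m$ satisfies $\mu(\{v\}\mid G_m)<4Lm$. For $m=k$ this follows from \eqref{eq:X}, and otherwise it holds by definition. So by Lemma~\ref{lem:closure}(c), round $m$ adds all of $E_m\cap R$ to $G^+$.

Let $m\geq 2$ and condition on everything before round $m$, which fixes $G_m$ and $E_m$. We have $G_{m/2}\supseteq G_m\cup(E_m\cap R)$ and $|R|\ge n/m$. Lemma~\ref{lem:sample} and \eqref{eq:X} now give
\[
\Ex\Big[\sum_{v\in E_m}\mu(\{v\}\mid G_{m/2})\Big]\ \le\ m\,\mu(E_m\mid G_m)\ \le\ m|X| .
\]
Each element of $E_m\setminus E_{m/2}$ contributes at least $2Lm$ to this sum, and all terms are non-negative. Hence $\Ex|E_m\setminus E_{m/2}|\le|X|/(2L)$. A pass has at most $L$ rounds, so $\Ex|X\setminus E_1|\le|X|/2$.

In the round with $m=1$ we have $R=V$, so all of $E_1$ is added. Thus each pass halves the expected size of $S^*\setminus G^+$. After $3L$ passes this expectation is at most $n\cdot2^{-3L}\le4^{-L}$, and the lemma follows from Markov's inequality.
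\end{proof}

\noindent
{\bf Remark.} {\em A single round with $m=k$ and $R=V$ would already add all of $S^*$. But it would offer a total reward of $nk$, which is too much for Lemmas~\ref{lem:batch} and~\ref{lem:full}. The sampling lets every round offer a total reward of only $\tO(n)$.}

\subsection{Full Algorithm for the Non-empty Problem}\label{sec:full}

Algorithm~\ref{alg:attempt} handles one value of $k$. It {\em records} non-empty sets as candidate answers, and it {\em emits} sets on which we will recurse. If it or one of its subroutines aborts, the attempt ends, and everything recorded or emitted so far is kept.

\begin{algorithm}[ht]
\caption{$\Attempt(k)$}\label{alg:attempt}
\begin{algorithmic}[1]
\State Draw $2^h$ independent uniform elements of $V$. Let $Z$ be the set of elements drawn.
\If{$h\le d_0$}
  \State For each $s\in Z$, record a minimizer of $f$ over the sets containing $s$ (Lemma~\ref{lem:sfm}). Stop.\label{line:direct}
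\EndIf
\State List $Z$ in any order, and let $\cQ_j$ cut the list at every position divisible by $2^{h-j}$. Set $p\gets M$.
\Loop \Comment{one {\em phase}}
  \State Use Lemma~\ref{lem:batch}, with $d=h$ and $R=\emptyset$, to compute $C_s=\cl_0(\{s\},\emptyset)$ for all $s\in Z$.\label{line:cores}
  \State Record every $C_s$, and let $\val(s)=f(C_s)+p|C_s|$. If $pk<1$, stop.\label{line:record}
  \State $\cP_h\gets\big\{\{s\}:\ s\in Z,\ \val(s)\le\min_{s'\in Z}\val(s')+pk\big\}$.\label{line:filter}
  \For{$d=h,h-1,\dots,d_0+1$}
    \State Run $\Grow(d,\cP_d)$.
    \State For each $G\in\cP_d$ that is not full: abort if $|G^+|>\Lambda/2^d$, and otherwise emit $G^+$.\label{line:emit}
    \State Take a maximal matching of the full groups, where $G$ may be matched to $H$ if $G^+\cap H^+\neq\emptyset$.
    \State $\cP_{d-1}\gets\{G\cup H:\ G\text{ is matched to }H\}\cup\{\text{unmatched full groups}\}$.
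  \EndFor
  \State $Z\gets\bigcup\cP_{d_0}$. If $Z=\emptyset$, stop.
  \State $\cQ_j\gets\{G\in\cP_j:\ G\subseteq Z\}$ for $d_0\le j\le h$, and $p\gets p/2$.
\EndLoop
\end{algorithmic}
\end{algorithm}

The price is $M/2^i$ in phase $i=0,1,\dots$, so there are at most $\log_2(Mk)+2\le L$ phases. We first bound the cost. These bounds hold for every $k$ and every outcome of the random choices.

\begin{lemma}\label{lem:cost}
In every phase, $\cQ$ is a hierarchy on $Z$ and $|\cP_d|\le2L\cdot2^d$ for all $d$. The attempt makes $n^2L^{O(1)}$ queries, and the sets $U$ that it emits satisfy $\sum_U|U|^2\le n^2/(2L)$.
\end{lemma}

\begin{proof}
The initial $\cQ$ is a hierarchy, with $|\cQ_j|\le2^j$. In any phase $|\cP_h|\le2^h$. By maximality of the matching, the unmatched full groups of $\cP_d$ have pairwise disjoint sets $G^+$. By Lemma~\ref{lem:full}(b) there are at most $2^d$ of them. Therefore
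\[
|\cP_{d-1}|\ \le\ \tfrac12|\cP_d|+2^{d-1},
\]
and by downward induction $|\cP_d|\le(h-d+1)2^d\le2L\cdot2^d$.

The groups in $\cP_d$ are pairwise disjoint, and each group in $\cP_{d-1}$ is a union of groups in $\cP_d$. So each group is either contained in the new set $Z$ or disjoint from it, and the new $\cQ$ is a hierarchy on $Z$.

Line~\ref{line:direct} makes at most $2^{d_0}=L^{O(1)}$ calls to Lemma~\ref{lem:sfm}. Otherwise there are at most $L$ phases. Each has one call to Lemma~\ref{lem:batch}, at most $n$ evaluations in Line~\ref{line:record}, and at most $2L$ calls to $\Grow$. This gives the query bound.

At depth $d$, a phase emits at most $2L\cdot2^d$ sets, each of size at most $\Lambda/2^d$. Summing over $d>d_0$ and over the phases,
\[
\sum_U|U|^2\ \le\ L\cdot\frac{2L\Lambda^2}{2^{d_0}}\ =\ \frac{64800\,L^{10}n^2}{2^{d_0}}\ \le\ \frac{n^2}{2L},
\]
since $2^{d_0}\ge2^{17}L^{11}$.
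\end{proof}

The next lemma shows that a phase restores lightness at the lower price.

\begin{lemma}\label{lem:phase}
Let $k$ be correct. Suppose a phase with price $p$ starts with a $2p$-light hierarchy and with some $s^*\in Z\cap S^*$. Then the phase does not abort, and it records a set of value at most $\lambda+pk$. If it continues past Line~\ref{line:record}, then $\{s^*\}\in\cP_h$, and $\mu_p(G)\le\Lambda/2^d$ for all $d$ and all $G\in\cP_d$.
\end{lemma}

\begin{proof}
Each source $s$ has $\mu_p(\{s\})\le2\mu_{2p}(\{s\})\le2\Lambda/2^h$, so Line~\ref{line:cores} does not abort. By definition $\val(s)=\lambda+p\,\mu_p(\{s\})\geq\lambda$. By Lemma~\ref{lem:mass}(c), $\val(s^*)\le\lambda+pk$, and so $f(C_{s^*})\le\lambda+pk$.

It follows that $\min_s\val(s)$ lies between $\lambda$ and $\lambda+pk$. Hence Line~\ref{line:filter} keeps $s^*$, and every source that it keeps has mass at most $2k$. By \eqref{eq:h}, $2k\le W/2^h$.

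We show by downward induction on $d$ that
\begin{equation}\label{eq:ind}
\mu_p(G)\ \le\ \big(2(h-d)+1\big)\frac W{2^d}\qquad\text{for all }G\in\cP_d .
\end{equation}
We have just seen this for $d=h$. Suppose it holds for some $d>d_0$. By Lemma~\ref{lem:full}(a), throughout $\Grow(d,\cP_d)$ we have
\[
|G^+|\ \le\ \mu_p(G^+)\ \le\ \big(2(h-d)+3\big)\frac W{2^d}\ \le\ \frac\Lambda{2^d},
\]
where the last step uses $2h+3\le5L$. So neither $\Grow$ nor Line~\ref{line:emit} aborts. If $G$ is matched to $H$, then $G^+$ and $H^+$ intersect, and Lemma~\ref{lem:mass}(a),(b) gives
\[
\mu_p(G\cup H)\ \le\ \mu_p(G^+)+\mu_p(H^+)\ \le\ \big(2(h-d)+3\big)\frac W{2^{d-1}} .
\]
This is \eqref{eq:ind} for $d-1$. An unmatched group satisfies the same bound. Finally, the right side of \eqref{e\-q:ind} is at most $\Lambda/2^d$.
\end{proof}

\begin{lemma}\label{lem:attempt}
If $k$ is correct, then with probability at least $1-3L^2\cdot4^{-L}$, $\Attempt(k)$ records a set of value $\lambda$ or emits a superset of $S^*$.
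\end{lemma}

\begin{proof}
The initial set $Z$ misses $S^*$ with probability at most $\exp(-2^hk/(2n))\le e^{-2L}\le4^{-L}$. Suppose it does not, and fix $s^*\in Z\cap S^*$. If $h\le d_0$, then Line~\ref{line:direct} records a set of value $\lambda$. So assume $h>d_0$.

The initial hierarchy is $2M$-light. Indeed, $f(Q)-\lambda\le2M$, so every $Q\in\cQ_j$ has
\[
\mu_{2M}(Q)\ \le\ 1+|Q|\ \le\ 2\cdot2^{h-j}\ \le\ 16Ln/2^j\ \le\ \Lambda/2^j .
\]
Now apply Lemma~\ref{lem:phase} to the phases in turn. As long as $s^*$ remains in $Z$, there is no abort, and a phase with price $p$ hands a $p$-light hierarchy to the next phase, whose price is $p/2$. There are two possibilities.
\begin{itemize}
\item The source $s^*$ is still in $Z$ in the phase with $pk<1$. That phase records a set of value less than $\lambda+1$. By integrality its value is $\lambda$.
\item In an earlier phase, the group $G$ containing $s^*$ is not full after some call to $\Grow$. Then $G^+$ is emitted.
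\end{itemize}
There are at most $2L^2$ calls to $\Grow$. Apply Lemma~\ref{lem:cover} to each call in which some group contains $s^*$, conditioning on the history before the call. By a union bound, the probability that the second case occurs with $S^*\not\subseteq G^+$ is at most $2L^2\cdot4^{-L}$.
\end{proof}

{\em Finishing up.} To solve the non-empty problem on $V$, run $\Attempt(k)$ for every power of two $k<2n$. Then recursively solve the non-empty problem for the restriction of $f$ to each emitted set. Return the set of least value recorded anywhere in the recursion.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:root} it suffices to run this algorithm on two instances of the non-empty problem.

{\bf Queries.} There are at most $L$ values of $k$. So by Lemma~\ref{lem:cost}, an instance of size $n$ makes $n^2L^{O(1)}$ queries of its own, and its children have squared sizes summing to at most $n^2/2$. The squared sizes of all the instances in the recursion therefore sum to at most $2n_0^2$. The total number of queries is $n_0^2L^{O(1)}$, and the recursion has at most $2\log_2n_0+1\le2L$ levels.

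{\bf Time.} There are $O(n_0^2)$ instances. Apart from the calls to Lemma~\ref{lem:sfm}, each one only samples and sorts elements, intersects sets and finds maximal matchings. All numbers passed to Lemma~\ref{lem:sfm} are rationals with $O(L)$ bits. So the running time is polynomial in $n_0$ and $\log M$.

{\bf Correctness.} Every recorded set is non-empty, so it is a feasible solution. Consider the one of the two instances whose optimum is smaller, and fix a minimizer $S^*$ of it. If an emitted set $U$ contains $S^*$, then $S^*$ is also a minimizer of the restriction to $U$. We follow such sets down the recursion, applying Lemma~\ref{lem:attempt} at each level. The probability that no optimal set is recorded is at most $2L\cdot3L^2\cdot4^{-L}$. Since $L^3\le2^L$ and $2^L\ge1024\,n_0$, this is at most $1/n_0$.
\end{proof}

\section{Quadratic Lower Bound}\label{sec:lower}

The hard functions hide the minimizer at a single pair, about which no other query gives any information.

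\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $n\ge3$. Define $g(\emptyset)=0$, $g(S)=n$ if $|S|=1$, and $g(S)=2n+2-|S|$ if $|S|\ge2$. For a pair $P\subseteq V$, let $f_P(P)=n-1$, and let $f_P(S)=g(S)$ for all $S\neq P$. All values lie in $\{0,\dots,2n\}$, and $P$ is the unique non-trivial minimizer of $f_P$.

Submodularity is equivalent to the inequalities
\[
f(S\cup\{u\})+f(S\cup\{v\})\ \ge\ f(S)+f(S\cup\{u,v\})\qquad\text{for distinct }u,v\notin S .
\]
The function $g$ satisfies them with slack $n+1$ when $|S|=1$, and with equality otherwise. The function $f_P$ is obtained from $g$ by lowering the value at $P$ by $n+1$. The set $P$ appears on the left side only when $|S|=1$, and then at most once. So $f_P$ is submodular.

Choose $P$ uniformly at random, and fix a deterministic algorithm making at most $q$ queries. Its run on $f_P$ is the same as its run on $g$ unless the latter queries $P$ within the first $q$ queries. So it returns $P$ for at most $q+1$ of the $\binom n2$ pairs. By averaging over the random bits, a randomized algorithm with success probability $2/3$ has $q+1\ge\frac23\binom n2$.
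\end{proof}

\section{Conclusion}

We showed that a non-trivial minimizer of any polynomially bounded submodular function can be found with $\tO(n^2)$ queries, which is optimal up to logarithmic factors. The key step is a dichotomy. When the price per element is lowered, a group of sources either grows into a small set that contains any small optimum it touches, or grows enough that it can usually be merged with another group.

Our algorithm uses randomness to choose the sources and the rewarded elements, and it needs $\log M$ phases to lower the price. We leave open whether $\tO(n^2)$ queries can be achieved deterministically, or with no dependence on $M$.

\appendix
\section{Missing Proofs}\label{app}

Note that $F_p$ is intersecting submodular, and that $F_p(Y)\ge|Y|$ for every non-empty $Y$.

\begin{proof}[Proof of Lemma~\ref{lem:mass}]
(a) Monotonicity is immediate, and $F_p(Y)\ge|Y|\ge|A|$ for $Y\supseteq A$. Both terms of $F_p(Y)$ are non-negative, so $F_p(Y)\le2F_{2p}(Y)$.

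(b) Let $Y\supseteq A$ and $Y'\supseteq B$ attain $\mu(A)$ and $\mu(B)$. They intersect, so
\[
\mu(A)+\mu(B)\ \ge\ F_p(Y\cup Y')+F_p(Y\cap Y')\ \ge\ \mu(A\cup B)+\mu(A\cap B).
\]
Dropping the last term gives $\mu(A\cup B)\le\mu(A)+\mu(B)$. Applying the inequality to $A\cup X$ and $A\cup X'$, and using monotonicity, gives $\mu(X\cup X'\mid A)\le\mu(X\mid A)+\mu(X'\mid A)$. Applying it to $A\cup X$ and $A'$, where $A'\supseteq A$, gives $\mu(X\mid A')\le\mu(X\mid A)$.

(c) The first claim holds because $F_p(S^*)=|S^*|$. For the second, let $Y\supseteq A$ attain $\mu(A)$. The set $Y\cap S^*$ is non-empty, so $f(Y\cap S^*)\ge\lambda=f(S^*)$. Hence
\[
f(Y\cup S^*)\ \le\ f(Y)+f(S^*)-f(Y\cap S^*)\ \le\ f(Y),
\]
and $\mu(A\cup S^*)\le F_p(Y\cup S^*)\le F_p(Y)+|S^*\setminus A|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:closure}]
Let $\phi(Y)=F_p(Y)-w|Y\cap R|$. It is submodular on the supersets of $A$, so its minimizers among them are closed under intersection. This shows that $C$ is well defined.

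(a) Let $C'=\cl_w(A',R')$. By the optimality of $C'$,
\[
F_p(C\cup C')-F_p(C')\ \ge\ w\,|(C\setminus C')\cap R'|\ \ge\ w\,|(C\setminus C')\cap R| .
\]
By submodularity the left side is at most $F_p(C)-F_p(C\cap C')$. Therefore $\phi(C\cap C')\le\phi(C)$. As $C\cap C'\supseteq A$, the minimality of $C$ gives $C\subseteq C'$.

(b) Comparing $C$ with a set attaining $\mu(A)$ gives $\phi(C)\le\mu(A)$, that is, $F_p(C)\le\mu(A)+w|I|$. Both $|C|$ and $\mu(A\cup I)$ are at most $F_p(C)$.

(c) Every $Y\supseteq A$ with $v\notin Y$ has $F_p(Y)\ge\mu(A)>\mu(A\cup\{v\})-w$. So $v\in\cl_w(A,\{v\})$, and this set is contained in $C$ by (a).

(d) Since $C\subseteq D$, we may search among the sets $Y$ with $A\subseteq Y\subseteq D$. Up to an additive constant, $p\,\phi(Y)$ equals $f(Y)+p|Y|-pw|Y\cap R|$. This can be evaluated with one query, and it is a multiple of $2^{-i}$. After adding the term $2^{-i}|Y|/(n+1)$, the set $C$ is the unique minimizer. The resulting function of $Y\setminus A$ is submodular on $D\setminus A$, so Lemma~\ref{lem:sfm} applies.
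\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
Reveal $R$ in a uniformly random order $v_1,\dots,v_r$, and let $A_i=A\cup(E\cap\{v_1,\dots,v_i\})$. Given $v_1,\dots,v_i$ with $i<r$, the next element is uniform among the $n-i$ others. Elements of $E$ that were already revealed have $\mu(\{v\}\mid A_i)=0$. So
\[
\Ex\big[\mu(A_{i+1})-\mu(A_i)\ \big|\ v_1,\dots,v_i\big]\ =\ \frac1{n-i}\sum_{v\in E}\mu(\{v\}\mid A_i).
\]
By Lemma~\ref{lem:mass}(b), $\mu(\{v\}\mid A_i)\ge\mu(\{v\}\mid A_r)\geq0$. Taking expectations and summing over $i$,
\[
\mu(E\mid A)\ \ge\ \Ex\big[\mu(A_r)-\mu(A_0)\big]\ \ge\ \frac rn\,\Ex\Big[\sum_{v\in E}\mu(\{v\}\mid A_r)\Big].\qedhere
\]
\end{proof}

\end{document}
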